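\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{example}[subsubsection]{Example}
\newtheorem{remarks}[subsubsection]{Remarks}
\numberwithin{equation}{subsection}
\newcommand{\BA}{\mathbb A}\newcommand{\BB}{\mathbb B}\newcommand{\BC}{\mathbb C}
\newcommand{\BF}{\mathbb F}\newcommand{\BG}{\mathbb G}\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}\newcommand{\BR}{\mathbb R}\newcommand{\BZ}{\mathbb Z}
\newcommand{\CA}{\mathcal A}\newcommand{\CE}{\mathcal E}\newcommand{\CN}{\mathcal N}
\newcommand{\CO}{\mathcal O}\newcommand{\CS}{\mathcal S}\newcommand{\CT}{\mathcal T}
\newcommand{\Fl}{\mathcal F\ell}\newcommand{\fu}{\mathfrak u}
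\newcommand{\wh}{\widehat}\newcommand{\wt}{\widetilde}\newcommand{\ov}{\overline}
\newcommand{\HT}{\pi_{\mathrm{HT}}}\newcommand{\Ban}{\mathcal{BC}}
\DeclareMathOperator{\SU}{SU}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sh}{Sh}\DeclareMathOperator{\Igs}{Igs}\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Spa}{Spa}\DeclareMathOperator{\Spd}{Spd}

\begin{document}

\title{On the congruence kernel of unitary groups of signature $(n-1,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the congruence subgroup problem for solvable quotients for a class of cocompact arithmetic lattices in $\SU(n-1,1)$, which is nonempty for every composite $n$. Suppose that the defining group becomes $\SL_r(D)$ at a place above $p$, where $r\geq2$ and $D$ is a noncommutative division algebra. We prove that every finite quotient of order prime to $p$ of a congruence subgroup is a congruence quotient. If this happens for two primes $p$, then the congruence kernel is perfect. The proof combines the Hodge--Tate period map with the Galois action on CM points. Among the consequences are:
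(1) the integral first homology of all congruence subgroups;
(2) superrigidity for rational representations of dimension less than $p-1$;
(3) a rank one version, for solvable quotients, of Deligne's theorem on central extensions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $G$ be a simply connected, absolutely almost simple group over a number field $k$, with $G(k\otimes\BR)$ noncompact. Write $\BA$ for the finite adeles of $k$. The completion $\wh G$ of $G(k)$ with respect to its arithmetic subgroups sits in an exact sequence
\begin{equation}\label{eq:C}
1\longrightarrow C\longrightarrow \wh G\overset{\pi}{\longrightarrow} G(\BA)\longrightarrow 1.
\end{equation}
The congruence subgroup problem asks for the profinite group $C$, called the \emph{congruence kernel}. Serre \cite{Se70} conjectured that $C$ is finite in real rank at least two and infinite in real rank one; see \cite{PR10} for a survey.

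In rank one, the classical proofs that $C$ is infinite all produce abelian quotients of $C$. They come from a positive first Betti number \cite{Se70,Mi76,Ka77}, or from a large pro-$\ell$ completion \cite{Lu83}. Such quotients are governed by the formula
\[
\Hom_{\mathrm{cts}}(C,\BZ/m)=\varinjlim_\Gamma H^1(\Gamma,\BZ/m),
\]
where $\Gamma$ runs over the congruence subgroups. We call $C$ \emph{perfect} if it has no nontrivial finite abelian quotient. This holds exactly when every finite solvable quotient of every congruence subgroup is a congruence quotient. Deciding whether it holds is the solvable part of the congruence subgroup problem.

\subsection{Unitary groups of signature $(n-1,1)$}\label{intro:unitary}
From now on, $k$ is totally real and $F/k$ is a totally imaginary quadratic extension. Let $A$ be a central simple $F$-algebra of degree $n\geq3$, with an involution $*$ inducing the conjugation of $F/k$. We put $G=\SU(A,*)$ and assume that
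\begin{equation}\label{eq:sig}
G(k\otimes\BR)\simeq \SU(n-1,1)\times \SU(n)^{[k:\BQ]-1}.
\end{equation}
Up to commensurability, these groups give all arithmetic lattices in $\SU(n-1,1)$.

When $A$ is a matrix algebra over $F$, theta series give congruence subgroups with positive first Betti number \cite{Ka77}, and $C$ is infinite. Division algebras behave differently. Rapoport and Zink \cite{RZ82}, Rogawski \cite{Ro90} and Clozel \cite{Cl93} proved vanishing theorems for the first Betti numbers of their congruence subgroups. Those theorems do not see torsion, so they do not control the abelian quotients of $C$. The vanishing theorems for torsion of Emerton and Gee \cite{EG15}, Boyer \cite{Bo19}, and Caraiani and Scholze \cite{CS17} apply after localizing at a suitably generic system of Hecke eigenvalues, which is not enough for this purpose either.

\begin{definition}
A finite place $v$ of $k$ is called \emph{mixed} if $G_{k_v}\simeq\SL_r(D)$, where $r\geq 2$ and $D$ is a central division algebra over $k_v$ of degree $s\geq2$. We write $P(G)$ for the set of residue characteristics of the mixed places.
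\end{definition}

Our main theorem shows that one mixed place determines all quotients of order prime to its residue characteristic.

\begin{theorem}\label{thm:main}
Let $p\in P(G)$. Then $C$ has no nontrivial finite quotient of order prime to $p$. Equivalently, every homomorphism from a congruence subgroup of $G(k)$ to a finite group of order prime to $p$ is trivial on a congruence subgroup.
\end{theorem}

No condition is imposed on the level, at $p$ or elsewhere. Since a simple abelian group has prime order, we get the following.

\begin{corollary}\label{cor:perfect}
If $P(G)$ has at least two elements, then $C$ is perfect. Thus every finite solvable quotient of a congruence subgroup of $G(k)$ is a congruence quotient.\qed
\end{corollary}

\begin{example}
Let $n=rs$ with $r,s\geq2$, and let $P$ be a nonempty finite set of primes. Take $k=\BQ$ and an imaginary quadratic field $F$ in which each $p\in P$ splits. Let $\Delta$ be the central division algebra over $F$ with invariants $1/s$ and $-1/s$ at the two places above each $p\in P$, and $0$ elsewhere. Its corestriction to $\BQ$ is trivial, so $A=M_r(\Delta)$ has an involution of the second kind. Twisting by a suitable hermitian element gives the signature $(n-1,1)$, and then $P(G)=P$.

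For instance, let $B$ be the rational quaternion algebra of discriminant $65$. Then $A=M_2(B\otimes\BQ(i))$ gives lattices in $\SU(3,1)$ with perfect congruence kernel.
\end{example}

\begin{remarks}
(i) We know of no earlier lattice in $\SU(n-1,1)$ for which the conclusion of Corollary \ref{cor:perfect} has been established. For a particular Kleinian group and the prime $\ell=3$, Boston and Ellenberg \cite{BE06} identified the pro-$\ell$ completion with a congruence completion.

(ii) We do not decide Serre's conjecture for these groups. By Theorem \ref{thm:main}, it can hold only if $C$ has a finite simple quotient whose order is divisible by every prime in $P(G)$. Our method says nothing about such quotients. It also says nothing when $n$ is prime, as there are then no mixed places.
\end{remarks}

\subsection{Hecke operators at a mixed place}
For a finite group $Q$, let $H^1(C,Q)$ be the set of continuous homomorphisms $C\to Q$ up to conjugation. The group $G(\BA)$ acts on it through \eqref{eq:C}. We deduce Theorem \ref{thm:main} from two statements, of which the first is the essential one.

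\begin{theorem}\label{thm:local}
Let $v\mid p$ be a mixed place, and let $Q$ be a finite group of order prime to $p$. Then $G(k_v)$ acts trivially on $H^1(C,Q)$.
\end{theorem}

\begin{proposition}\label{prop:S}
Let $v$ be a finite place at which $G$ is isotropic, and let $K^v\subset G(\BA^v)$ be a compact open subgroup. Then every subgroup of finite index in $G(k)\cap K^v$ contains $G(k)\cap K'^v$ for some compact open subgroup $K'^v\subset K^v$.
\end{proposition}

Here is the idea of Theorem \ref{thm:local}. A class in $H^1(C,Q)$ gives a $Q$-torsor on a compact unitary Shimura variety. At infinite level this variety has a Hodge--Tate period map to $\BP^{n-1}$. The decomposition $D^r=D\oplus D^{r-1}$ defines complementary linear subspaces $L\simeq\BP^{s-1}$ and $L'\simeq\BP^{n-s-1}$. Over $L$, the action of a unipotent subgroup of $G(k_v)$ extends to a family of connected groups, and so it cannot move a torsor of degree prime to $p$. On the other hand, $L'$ has codimension $s\geq2$, so there is a complete intersection curve whose periods avoid $L'$. A Hecke operator pushes the periods of this curve arbitrarily close to $L$. The Lefschetz theorem then carries the invariance to the whole variety.

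\begin{remarks}
(i) The connected groups above appear in the work of Caraiani and Scholze \cite{CS17}, and were studied for modular curves by Howe \cite{Ho20}. We obtain their action from the Igusa stacks of Daniels, van Hoften, Kim and Zhang \cite{DHKZ}. The curve is constructed from Scholze's formal models \cite{Sc15}.

(ii) Proposition \ref{prop:S} is a case of the higher rank part of Serre's conjecture. The literature does not cover anisotropic groups of type $A$ in general, cf.\ \cite{PR10,Ra26}, so we include a proof. It uses Ihara's point of view on Hecke equivariant covers \cite{Ih08}, and an approximation argument modelled on the centrality criteria of Prasad and Rapinchuk \cite{PR16}. It also uses the recent proof of the Margulis--Platonov conjecture \cite{OAI}, on which Theorem \ref{thm:local} does not depend.
\end{remarks}

\subsection{The structure of the paper}
Section \ref{sec:setup} fixes notation and states the results that we quote. Section \ref{sec:local} proves Theorem \ref{thm:local}, and Section \ref{sec:S} proves Proposition \ref{prop:S}. The two are combined in Section \ref{sec:main}. Section \ref{sec:app} contains the applications. Section \ref{sec:homotopy} proves a homotopy statement needed in Section \ref{sec:local}.

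\section{Congruence kernels and Shimura varieties}\label{sec:setup}

\subsection{Basic setup}
\subsubsection{Notation}
We keep the notation of \S\ref{intro:unitary}. For a compact open subgroup $K\subset G(\BA)$, put $\Gamma_K=G(k)\cap K$. In \eqref{eq:C}, the subgroup $G(k)$ is dense in $\wh G$, the map $\pi$ is open, and $\pi^{-1}(K)$ is the profinite completion $\wh\Gamma_K$. Since $C=\bigcap_K\wh\Gamma_K$, we have
\begin{equation}\label{eq:colim}
H^1(C,Q)=\varinjlim_K\Hom(\Gamma_K,Q)/\text{conjugation}.
\end{equation}
In particular, $G(\BA)$ acts on this set with open stabilizers.

For a finite place $v$, let $\BA^v$ denote the finite adeles away from $v$. Completing $G(k)$ with respect to the subgroups of finite index in the groups $G(k)\cap K^v$ gives a sequence
\begin{equation}\label{eq:Cv}
1\longrightarrow C^{(v)}\longrightarrow \wh G^{(v)}\overset{\pi}{\longrightarrow} G(\BA^v)\longrightarrow 1
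\end{equation}
with the analogous properties; see \cite[\S2.2]{PR10}.

\subsubsection{Local groups}\label{sss:local}
Let $u$ be a finite place at which $G$ is isotropic. Then $G(k_u)$ has no proper noncentral normal subgroup \cite[\S7.2]{PlR}, and every proper open subgroup of $G(k_u)$ is compact \cite{Pr82}. We write $\CA$ for the finite set of finite places at which $G$ is anisotropic, and put $G_\CA=\prod_{u\in\CA}G(k_u)$. This is a profinite group.

\subsection{Normal subgroups and the metaplectic kernel}
The following is the Margulis--Platonov conjecture for $G$.

\begin{theorem}[\cite{OAI}]\label{thm:MP}
Every noncentral normal subgroup of $G(k)$ is the inverse image of an open normal subgroup of $G_\CA$.
\end{theorem}

Given this, the computation of the metaplectic kernel by Prasad and Rapinchuk \cite{PR96} has the following consequences; see \cite[\S3.6 and Theorems 2, 3]{PR10}. Part (i) uses that $\SU(n-1,1)$ is not topologically simply connected.

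\begin{theorem}\label{thm:meta}
\begin{enumerate}
\item[(i)] Every $\wh G$-invariant continuous character of $C$ is trivial.
\item[(ii)] If $G$ is isotropic at $v$ and $C^{(v)}$ is central in $\wh G^{(v)}$, then $C^{(v)}=1$.
\item[(iii)] The classes of topological central extensions of $G(k\otimes\BR)\times G(\BA)$ by $\BR/\BZ$ which split over $G(k)$ form a group of order at most $2$.
\end{enumerate}
\end{theorem}

\subsection{The Shimura variety}\label{ss:shimura}
Let $H$ be the $\BQ$-group of those $g\in A^\times$ for which $gg^*$ is a rational scalar. Its derived group is $\Res_{k/\BQ}G$. It carries a Shimura datum of PEL type, cf.\ \cite{Ko92}, whose connected symmetric domain is the complex ball $\BB$ of dimension $n-1$. Over $\ov\BQ\subset\BC$, the group $H$ is a product of $\BG_m$ and of one copy of $\GL_n$ for each real place of $k$. We call the copy at the noncompact place \emph{distinguished}. Up to a central cocharacter, the Hodge cocharacter is $\pm(1,0,\dots,0)$ in the distinguished factor.

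Let $E$ be the reflex field. We refer to \cite{De79} for the canonical model $\Sh$ over $E$. The neutral component of the tower $\Sh_{\ov\BQ}$ is $X=\varprojlim_K X_K$, where
\[
X(\BC)=G(k)\backslash\bigl(\BB\times G(\BA)\bigr),\qquad X_K(\BC)=\Gamma_K\backslash\BB .
\]
All levels are taken to be neat. The stabilizer $\Sigma\subset\Gal(\ov\BQ/E)$ of this component acts on $X$ and commutes with $G(\BA)$.

By \eqref{eq:colim} and the Riemann existence theorem, $H^1(C,Q)$ is the set of isomorphism classes of \'etale $Q$-torsors on $X$. This identification is $G(\BA)$-equivariant, where $g$ acts on $X$ as right translation by $g^{-1}$. Indeed, this is clear for the dense subgroup $G(k)$, and both actions have open stabilizers.

\subsection{The Hodge--Tate period map}\label{ss:HT}
Suppose that $v\mid p$ is mixed. Then $G$ is anisotropic over $k$. Otherwise its rank at each real place would be at least the index of $A$, which is at least $2$. Hence the Shimura varieties are projective.

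Fix an embedding $\ov\BQ\to\BC_p$ whose composite with the noncompact real embedding of $k$ induces $v$. For a sufficiently small level $K^p$ of $H$ away from $p$, consider the spatial diamond
\[
\CS=\varprojlim_{K_p}\,(\Sh_{K^pK_p,\BC_p})^{\diamondsuit}.
\]
It has an $H(\BQ_p)$-equivariant period map $\HT:\CS\to\Fl$, see \cite{Sc15,CS17}. Here $\Fl\simeq\BP^{n-1}_{\BC_p}$, and $H_{\BC_p}$ acts through the standard representation of its distinguished factor, or through the dual one.

The flag variety is also a minuscule Schubert variety in the $B_{\mathrm{dR}}^+$-Grassmannian. Thus a point $x$ of $\Fl$ with values in a perfectoid space $T$ defines an $H$-bundle $\CE_x$ on the Fargues--Fontaine curve of $T$, trivialized away from the divisor $\infty$ of the untilt. This is the Beauville--Laszlo map $\Fl\to\Bun_H$ of \cite{FS}. An element $g\in H(\BQ_p)$, acting on the trivial bundle, induces an isomorphism $g:\CE_x\to\CE_{gx}$.

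\begin{theorem}[{\cite[Theorem I]{DHKZ}}]\label{thm:igusa}
There are a v-stack $\Igs$ over $\Bun_H$ and an isomorphism
\[
\CS\simeq\Igs\times_{\Bun_H}\Fl
\]
over $\Fl$. It is $H(\BQ_p)$-equivariant for the trivial action on $\Igs$ and $\Bun_H$.
\end{theorem}

The cited theorem holds for Shimura data of Hodge type and concerns the good reduction locus, which is the whole space in the compact case. Accordingly, we write the points of $\CS$ as triples $(y,x,\alpha)$, where $\alpha$ identifies the bundle of $y\in\Igs$ with $\CE_x$. The action is $g(y,x,\alpha)=(y,gx,g\circ\alpha)$.

\begin{theorem}[\cite{Sc15}]\label{thm:model}
There are a level $K_p$, a projective flat formal model $\mathfrak X$ of $\Sh_{K^pK_p,\BC_p}$, a morphism $f:\Fl\to\BP^N$ and a finite morphism $\bar f:\mathfrak X_{\ov\BF_p}\to\BP^N_{\ov\BF_p}$ such that
\[
\bar f(\mathrm{sp}(z))=\mathrm{sp}(f(\HT(z)))\quad\text{for all }z\in|\CS|,
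\]
where $\mathrm{sp}$ denotes specialization.
\end{theorem}

This is the construction in the proof of \cite[Theorem 4.3.1]{Sc15}. The map $f$ is given by Pl\"ucker coordinates for a symplectic embedding. By \cite[Theorem 4.1.1]{Sc15}, the preimages of the standard affinoids of $\BP^N$ come from affinoids at finite level, on which these coordinates can be approximated. Then \cite[Lemma 2.1.1]{Sc15} gives $\mathfrak X$ and an ample line bundle on it, generated on the special fiber by the reduced coordinates. These sections define $\bar f$, which is finite by ampleness.

\section{Covers of degree prime to $p$ at a mixed place}\label{sec:local}
In this section we prove Theorem \ref{thm:local}, in the setting of \S\ref{ss:HT}.

\subsection{Two linear subspaces}
The place $v$ splits in $F$, so $\Res_{k_v/\BQ_p}\GL_r(D)$ is a direct factor of $H_{\BQ_p}$. By our choice of embedding, its base change to $\BC_p$ contains the distinguished factor. Consider the cocharacter
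\[
\lambda(z)=\mathrm{diag}(z^{r-1},z^{-1},\dots,z^{-1})\in\SL_r(D).
\]
Let $M\subset H_{\BQ_p}$ be its centralizer. Let $U^\pm$ be the unipotent radicals of the two parabolic subgroups with Levi factor $M$. They are vector groups, and we identify $U^\pm(\BQ_p)\subset G(k_v)$ with $\fu^\pm=\mathrm{Lie}\,U^\pm\simeq D^{r-1}$.

Choose homogeneous coordinates $(x',x'')$ on $\Fl$ adapted to $D^r=D\oplus D^{r-1}$, so that $x'$ has $s$ entries and $x''$ has $n-s$ entries. Put
\[
L=\{x''=0\},\qquad L'=\{x'=0\},\qquad W_j=\{|x''|\leq|p|^j|x'|\}\quad(j\in\BZ),
\]
where $|\cdot|$ is the maximum norm. The $W_j$ are quasicompact open subsets with intersection $L$ and union $\Fl\setminus L'$. For one of the two elements $t=\lambda(p)^{\pm1}\in G(k_v)$ we have
\begin{equation}\label{eq:contract}
tW_j=W_{j+r}.
\end{equation}

\begin{lemma}\label{lem:positive}
For one choice of $\fu\in\{\fu^+,\fu^-\}$, there is a vector bundle $\CN$ on the relative Fargues--Fontaine curve over $L$ with the following properties.
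\begin{enumerate}
\item[(i)] Sections $\nu$ of $\CN_x$ define automorphisms $1+\nu$ of $\CE_x$, functorially in $x\in L(T)$.
\item[(ii)] The bundle $\CN$ contains $\fu\otimes\CO$. Each $\nu\in\fu$, viewed in $G(k_v)$, fixes $L$ pointwise and acts on $\CE_x$ by $1+\nu$.
\item[(iii)] At each geometric point of $L$, all slopes of $\CN$ are positive.
\end{enumerate}
\end{lemma}

\begin{proof}
The subspace $L$ is a flag variety of $M$, for a conjugate $\mu$ of the cocharacter defining $\Fl$. Hence $\CE|_L$ is induced from an $M$-bundle $\CE_M$, which is a modification of type $\mu$ of the trivial one. Put $\CN^\pm=\CE_M\times^M\fu^\pm$. The $M$-equivariant inclusions $U^\pm\subset H$ give (i) for both signs.

Up to a central cocharacter of $H$, the cocharacter $\mu$ is $\pm(1,0,\dots,0)$ in the block $\GL_s$ of the distinguished factor. So its weights on $\fu^+\otimes\BC_p$ are $0$ and $\epsilon$, where $\epsilon=\pm1$ occurs $n-s$ times. Its weights on $\fu^-\otimes\BC_p$ are $0$ and $-\epsilon$. For one of the two signs, therefore, $\CN=\CN^\pm$ contains $\fu\otimes\CO$, with a quotient of length $n-s>0$ at $\infty$. For $\nu\in\fu$, the automorphism $1+\nu$ of $\CE_x$ agrees away from $\infty$ with the action of $\nu\in G(k_v)$ on the trivial bundle. This gives (ii).

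Let $x$ be a geometric point. The bundle $\CN_x$ is generically generated by $\fu$, so its slopes are nonnegative, and restriction embeds $\Hom(\CN_x,\CO)$ into the dual space $\fu^*$. The image is a proper subspace, because $\CN_x\neq\fu\otimes\CO$. It is stable under the subgroup $\GL_{r-1}(D)$ of $M(\BQ_p)$, because this subgroup fixes $x$. Since $D$ is a division algebra, $\GL_{r-1}(D)$ is transitive on the nonzero vectors of $\fu$. Hence $\fu^*$ is irreducible and $\Hom(\CN_x,\CO)=0$. This excludes the slope $0$.
\end{proof}

\subsection{Invariance over $L$}
For a vector bundle $\CN$ on the relative Fargues--Fontaine curve over $Z$, we write $\Ban(\CN)\to Z$ for its Banach--Colmez space, that is, the v-sheaf of its global sections.

\begin{proposition}\label{prop:homotopy}
Let $Z$ be a diamond over $\Spd\BC_p$, and let $\CN$ be a vector bundle of constant rank with positive slopes at all geometric points of $Z$. Let $Q$ be a finite group of order prime to $p$, and let $\CT$ be a $Q$-torsor on $\Ban(\CN)$. Then $\nu^*\CT\simeq0^*\CT$ for every section $\nu:Z\to\Ban(\CN)$.
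\end{proposition}

The proof does not involve Shimura varieties, and is given in Section \ref{sec:homotopy}.

\begin{corollary}\label{cor:nbhd}
Let $Y$ be a $Q$-torsor on $\CS$, where $p\nmid|Q|$, and let $\nu\in\fu\subset G(k_v)$. Then $\nu^*Y\simeq Y$ over $\HT^{-1}(W_j)$ for some $j$.
\end{corollary}

\begin{proof}
Put $Z=\HT^{-1}(L)$ and pull $\CN$ back to $Z$. Using Theorem \ref{thm:igusa} and Lemma \ref{lem:positive}(i), define
\[
a:\Ban(\CN)\longrightarrow\CS,\qquad \bigl((y,x,\alpha),\nu'\bigr)\longmapsto\bigl(y,x,(1+\nu')\circ\alpha\bigr).
\]
On the zero section, $a$ is the inclusion of $Z$. On the constant section $\nu$, it is the restriction of the Hecke operator $\nu$, by Lemma \ref{lem:positive}(ii). By Lemma \ref{lem:positive}(iii) we may apply Proposition \ref{prop:homotopy} to $a^*Y$. We obtain $\nu^*Y|_Z\simeq Y|_Z$.

Now $Z$ is the inverse limit of the spatial diamonds $\HT^{-1}(W_j)$. An isomorphism of finite \'etale covers over such a limit is defined at some finite stage \cite[Proposition 11.23]{Sc17}.
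\end{proof}

\subsection{A curve whose periods avoid $L'$}

\begin{lemma}\label{lem:curve}
For some level $K_p$, the neutral component of $\Sh_{K^pK_p,\BC_p}$ contains a smooth projective curve $R$ with the following properties.
\begin{enumerate}
\item[(i)] The curve $R$ is connected, and its \'etale fundamental group surjects onto that of the neutral component.
\item[(ii)] For some $j_0$, the inverse image of $R$ in $\CS$ lies in $\HT^{-1}(W_{j_0})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use the notation of Theorem \ref{thm:model}, and embed $\mathfrak X$ in a formal projective space. The points of $f(L')$ specialize into a closed subset of $\BP^N_{\ov\BF_p}$ of dimension at most
\[
\dim L'=n-s-1\leq n-3 .
\]
Since $\bar f$ is finite, the inverse image $\mathfrak Z\subset\mathfrak X_{\ov\BF_p}$ of this subset also has dimension at most $n-3$. Choose a linear subspace of codimension $n-2$ over $\ov\BF_p$ which misses $\mathfrak Z$. Its lifts to $\CO_{\BC_p}$ are Zariski dense in the Grassmannian over $\BC_p$. By Bertini's theorem, a general lift cuts the neutral component, which has dimension $n-1$, in a smooth curve $R$. The Lefschetz hyperplane theorem gives (i).

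No point of $R$ specializes into $\mathfrak Z$. So the inverse image of $R$ in $\CS$ maps into $\Fl\setminus L'=\bigcup_jW_j$. It is quasicompact, and (ii) follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}
Let $\xi\in H^1(C,Q)$. By \S\ref{ss:shimura}, it is represented by a torsor on the neutral component at some finite level, whose part away from $p$ we take as $K^p$. Extend it by the trivial torsor on the other components, and let $Y$ be its pullback to $\CS$.

Let $\nu\in\fu$. Choose $j$ as in Corollary \ref{cor:nbhd}, and $K_p$, $R$, $j_0$ as in Lemma \ref{lem:curve}. For $K_p'\subset K_p$, let $R(K_p')$ be the inverse image of $R$ in the neutral component of level $K^pK_p'$. It still satisfies Lemma \ref{lem:curve}(i). Put $\wt R=\varprojlim R(K'_p)^\diamondsuit$.

By \eqref{eq:contract}, some power $g$ of $t$ maps $\wt R$ into $\HT^{-1}(W_j)$. Hence
\[
g^*\nu^*Y|_{\wt R}\simeq g^*Y|_{\wt R}.
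\]
Both $g^*\nu^*Y$ and $g^*Y$ come from algebraic torsors at a finite level. By \cite[Proposition 11.23]{Sc17} and GAGA, they are already isomorphic over the projective curve $R(K'_p)$ for some $K'_p$. By the surjectivity on fundamental groups, they are isomorphic over the whole neutral component of that level.

The elements $g$ and $\nu$ of $G(k_v)$ preserve $X$. We conclude that $g^*\nu^*\xi=g^*\xi$, and so $\nu^*\xi=\xi$. As $\xi$ was arbitrary, the kernel of the action of $G(k_v)$ on $H^1(C,Q)$ contains $\fu$. By \S\ref{sss:local}, this kernel is $G(k_v)$.\qed

\section{Arithmetic subgroups with one place inverted}\label{sec:S}
In this section we prove Proposition \ref{prop:S}, which says that $C^{(v)}=1$. We work with the sequence \eqref{eq:Cv}. Fix a neat level $K^v$, and put $\Gamma=G(k)\cap K^v$ and $\wh\Gamma=\pi^{-1}(K^v)$. The group $\Gamma$ is finitely generated.

\subsection{CM points}
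Let $\wt F\subset\ov\BQ$ be the Galois closure of $F$. It contains $E$. We call a place $w$ of $k$ \emph{auxiliary} if $G$ is split at $w$ and the rational prime below $w$ splits completely in $\wt F$. There are infinitely many such places.

\begin{definition}
A maximal $k$-torus $T\subset G$ is called \emph{admissible} if $T(k\otimes\BR)$ is compact and, at some auxiliary place $w$, it is the norm one torus of the unramified extension of $k_w$ of degree $n$.
\end{definition}

\begin{lemma}\label{lem:CM}
Put $e_0=[\wt F:\BQ]\,(n!)^{[k:\BQ]}$. Let $T$ be admissible, and let $x\in\BB$ be fixed by $T(k\otimes\BR)$. For each $a\in T(\BA)$ there is $\sigma\in\Sigma$ such that
\[
\sigma[x,g]=[x,a^{e_0}g]\quad\text{for all }g\in G(\BA).
\]
\end{lemma}

\begin{proof}
Put $T_0=\Res_{k/\BQ}T$, and let $T_1$ be its centralizer in $H$. The Hodge cocharacter $\mu_x$ lies in $X_*(T_1)$. The group $\Gal(\ov\BQ/\wt F)$ acts on $X_*(T_1)$ through the Weyl group $S_n^{[k:\BQ]}$. So the compositum $E'$ of $\wt F$ and the splitting field of $T_1$ is Galois over $\BQ$, of degree dividing $e_0$.

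A suitable Frobenius element at the auxiliary place fixes $\wt F$ and acts as an $n$-cycle in the distinguished factor. Hence the differences of the conjugates of $\mu_x$ under its powers span the coroot lattice of that factor. The group $\Gal(\ov\BQ/\BQ)$ permutes the factors transitively, and $G$ is simply connected. Therefore the span of all conjugates of $\mu_x$ contains $X_*(T_0)$.

The reflex norm $\rho:\Res_{E'/\BQ}\BG_m\to T_1$ is given on cocharacters by the map $\BZ[\Gal(E'/\BQ)]\to X_*(T_1)$ sending $\tau$ to $\tau\mu_x$. Choose a $\BZ$-linear section of this map over $X_*(T_0)$, and take the sum of its Galois conjugates. We get a homomorphism $\iota:T_0\to\Res_{E'/\BQ}\BG_m$ such that $\rho\circ\iota$ is the $[E':\BQ]$-th power map. So $a^{e_0}$ is the reflex norm of a finite idele of $E'$.

The reciprocity law at the special point $x$ now gives $\sigma\in\Gal(\ov\BQ/E')$ satisfying the displayed formula. It sends a point of $X$ into $X$, so it lies in $\Sigma$.
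\end{proof}

\subsection{Equivariant torsors}
Fix a continuous homomorphism $\phi$ from $\wh\Gamma$ to a finite group $Q$, of arbitrary order.

\begin{lemma}\label{lem:conj}
There is an integer $e\geq1$ with the following property. Let $T$ be admissible, $\tau\in T(k)\cap\Gamma$ and $a\in T(\BA^v)$. If $b\in\wh G^{(v)}$ lifts $a^e$, then $b^{-1}\tau b\in\wh\Gamma$, and $\phi(b^{-1}\tau b)$ is conjugate to $\phi(\tau)$.
\end{lemma}

\begin{proof}
Consider the tower $X^v=(X_{K^vK_v})_{K_v}$. By strong approximation, the complex points of its limit are $\Gamma\backslash(\BB\times G(k_v))$. By an \emph{equivariant torsor} we mean a system of \'etale $Q$-torsors on this tower, compatible with pullback, together with a lift of the action of $G(k_v)$. The homomorphism $\phi$ defines one, whose member of level $K_v$ is
\[
\Gamma\backslash\bigl(\BB\times G(k_v)/K_v\times Q\bigr),\qquad \gamma(x,g,q)=(\gamma x,\gamma g,\phi(\gamma)q).
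\]
Call it $Y$. Conversely, pull an equivariant torsor back to $\BB\times G(k_v)$ and divide by $G(k_v)$. The result is a $\Gamma$-equivariant $Q$-torsor on the simply connected space $\BB$. By the Riemann existence theorem, equivariant torsors over $\ov\BQ$ are therefore classified by $\Hom(\Gamma,Q)$ modulo conjugation.

This set is finite, and $\Sigma$ acts on it by pullback. Choose $e_1\geq1$ such that all $e_1$-th powers in $\Sigma$ act trivially, and put $e=e_0e_1$.

Let $x$ be as in Lemma \ref{lem:CM}. Write $b=\gamma\kappa$ with $\gamma\in G(k)$ and $\kappa\in\wh\Gamma$. Since $a^e$ commutes with $\tau$, we have $b^{-1}\tau b\in\wh\Gamma$. Its conjugate $\tau'=\gamma^{-1}\tau\gamma$ by $\kappa$ therefore lies in $\Gamma$. The point $[x,a^e]$ of $X^v$ is represented by $(\gamma^{-1}x,\gamma^{-1})\in\BB\times G(k_v)$. Right translation by the $v$-component $\tau_v$ sends this pair to
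\[
(\gamma^{-1}x,\gamma^{-1}\tau)=\tau'\cdot(\gamma^{-1}x,\gamma^{-1}).
\]
So it fixes $[x,a^e]$, and acts on the fiber of $Y$ there through the conjugacy class of $\phi(\tau')^{-1}$. In the same way it fixes $[x,1]$, and acts on that fiber through the class of $\phi(\tau)^{-1}$.

By Lemma \ref{lem:CM}, there is $\sigma\in\Sigma$ with $\sigma^{e_1}[x,1]=[x,a^e]$. The automorphism $\sigma^{e_1}$ commutes with $\tau_v$ and preserves the isomorphism class of the equivariant torsor $Y$. Hence the two conjugacy classes agree.
\end{proof}

\subsection{Normalizers}

\begin{lemma}\label{lem:normalizer}
The normalizer of $N=C^{(v)}\cap\ker\phi$ has finite index in $\wh G^{(v)}$.
\end{lemma}

\begin{proof}
The normalizer contains $\wh\Gamma$, so it is the inverse image of an open subgroup $J\subset G(\BA^v)$. Since $G_\CA$ is compact, it is enough to show that $G(k_u)\subset J$ for each finite place $u\notin\CA\cup\{v\}$. By \S\ref{sss:local}, it is enough to show that $J\cap G(k_u)$ is not compact.

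Choose a maximal $k_u$-torus $T_u$ and an element $a_0\in T_u(k_u)$ which generates an unbounded subgroup. Let $b_0\in\wh G^{(v)}$ lift $a_0^e$, with $e$ as in Lemma \ref{lem:conj}. We show that $b_0$ normalizes $N$.

Choose an open normal subgroup $\Omega\subset\wh\Gamma$ such that $\Omega$ and $b_0^{-1}\Omega b_0$ lie in $\ker\phi$. Choose a compact open subgroup $V\subset G(k_u)\cap\pi(\Omega)$. Finally, choose an auxiliary place $w\neq u,v$, and a torus $T_w\subset G_{k_w}$ as in the definition of admissibility.

Let $c\in N$. Consider the elements $g\in c\Omega$ such that $\pi(g)_u$ is $V$-conjugate to a regular element of $T_u(k_u)$, and $\pi(g)_w$ is conjugate to a regular element of $T_w(k_w)$. They form an open set. It is nonempty, since $\pi(c\Omega)=\pi(\Omega)$ and both tori have regular elements arbitrarily close to $1$.

The group $G(k)$ is dense in $\wh G^{(v)}\times G(k\otimes\BR)$. Indeed, $\Gamma$ is dense in $G(k\otimes\BR)$ by strong approximation with respect to $v$, and so are its subgroups of finite index, because $G(k\otimes\BR)$ is connected. Hence the open set above contains an element $\tau\in\Gamma$ which is regular elliptic at every real place. Its centralizer $T$ is admissible, and $T_{k_u}=hT_uh^{-1}$ for some $h\in V$.

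Lift $h$ to $\hat h\in\Omega$. We apply Lemma \ref{lem:conj} with $a=ha_0h^{-1}$ and $b=\hat hb_0\hat h^{-1}$. Since $\tau\in c\Omega\subset\ker\phi$, it gives $\phi(b^{-1}\tau b)=1$. As $\hat h\in\ker\phi$, this means that
\[
b_0^{-1}(\hat h^{-1}\tau\hat h)\,b_0\in\ker\phi .
\]
But $\hat h^{-1}\tau\hat h\in c\Omega$ and $b_0^{-1}\Omega b_0\subset\ker\phi$, so $b_0^{-1}cb_0\in N$. Thus $b_0^{-1}Nb_0\subset N$. The two groups have the same finite index in $C^{(v)}$, so they are equal.
\end{proof}

\subsection{Proof of Proposition \ref{prop:S}}
By Lemma \ref{lem:normalizer}, the open subgroups $N\subset C^{(v)}$ which are normal in $\wh G^{(v)}$ form a basis of neighborhoods of $1$. By Theorem \ref{thm:meta}(ii), it suffices to show that each of the finite groups $\Phi=C^{(v)}/N$ is central in $\mathcal G=\wh G^{(v)}/N$.

We first note that every continuous homomorphism from $\mathcal G$ to a finite group kills $\Phi$. By Theorem \ref{thm:MP}, its kernel in $G(k)$ is the inverse image of an open subgroup of $G_\CA$. The closure of this kernel is the inverse image of the same subgroup in $\mathcal G$, and this contains $\Phi$.

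Write $G(\BA^v)=G_\CA\times G'$, and let $\mathcal G'\subset\mathcal G$ be the inverse image of $G'$. Applied to the action $\mathcal G\to\mathrm{Aut}(\Phi)$, the preceding argument shows that $\mathcal G'$ centralizes $\Phi$. Let $\mathcal G''$ be the closure of the commutator subgroup of $\mathcal G'$. It surjects onto $G'$, because $G'$ is topologically perfect and $\Phi$ is finite. So $\mathcal G/\mathcal G''$ is profinite, and hence $\Phi\subset\mathcal G''$.

An element of $\mathcal G$ lying over $G_\CA$ acts trivially on $G'=\mathcal G'/\Phi$. Since $\Phi$ is central in $\mathcal G'$, it fixes all commutators in $\mathcal G'$. It therefore centralizes $\mathcal G''$, and in particular $\Phi$. Such elements generate $\mathcal G$ together with $\mathcal G'$, so $\Phi$ is central.\qed

\section{Proof of the main theorem}\label{sec:main}
We return to the sequence \eqref{eq:C}, and let $v\mid p$ be a mixed place.

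\subsection{Homomorphisms that extend across $v$}

\begin{lemma}\label{lem:extend}
Let $K^v\subset G(\BA^v)$ be a compact open subgroup. Every continuous homomorphism from $\pi^{-1}(K^v\times G(k_v))$ to a finite group is trivial on $C$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:S}, it is trivial on $G(k)\cap K'^v$ for some $K'^v$. This group is dense in the open subgroup $\pi^{-1}(K'^v\times G(k_v))$ of $\wh G$, which contains $C$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
The two assertions are equivalent by \eqref{eq:colim}. Suppose that $\psi:C\to Q$ is a continuous surjection onto a finite simple group of order prime to $p$.

\smallskip
\noindent\textbf{Case 1.} The group $Q$ is not abelian. By Theorem \ref{thm:local}, the class of $\psi$ is fixed by $K^v\times G(k_v)$ for some $K^v$. For $g\in\pi^{-1}(K^v\times G(k_v))$ there is thus a unique $\theta(g)\in Q$ with
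\[
\psi(gcg^{-1})=\theta(g)\psi(c)\theta(g)^{-1}\quad\text{for all }c\in C.
\]
The map $\theta$ is a homomorphism extending $\psi$. It is continuous, since near $1$ it agrees with any continuous extension of $\psi$ to an open subgroup. This contradicts Lemma \ref{lem:extend}.

\smallskip
\noindent\textbf{Case 2.} We have $Q=\BZ/\ell$ with $\ell\neq p$. Put $\wh G_v=\pi^{-1}(G(k_v))$. This normal subgroup of $\wh G$ fixes $\psi$, by Theorem \ref{thm:local}. Let $g\in\pi^{-1}(G(\BA^v))$. For $y\in\wh G_v$ the commutator $gyg^{-1}y^{-1}$ lies in $C$, and
\[
\theta(y)=\psi(gyg^{-1}y^{-1})
\]
defines a continuous homomorphism $\wh G_v\to Q$. Its restriction to $C$ is the character $\chi(c)=\psi(gcg^{-1})-\psi(c)$.

Extend $\chi$ to a continuous homomorphism $\phi:\wh\Gamma_K\to Q$, with $K=K^v\times K_v$. After shrinking $K_v$, the homomorphisms $\phi$ and $\theta$ agree on $\wh\Gamma_K\cap\wh G_v=\pi^{-1}(K_v)$. A conjugate of $\theta$ under $\wh\Gamma_K$ has the same restriction to $C$. It therefore differs from $\theta$ by a character of the perfect group $G(k_v)$, and so equals $\theta$. It follows that $\phi$ and $\theta$ combine to a continuous homomorphism on
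\[
\wh\Gamma_K\cdot\wh G_v=\pi^{-1}(K^v\times G(k_v)).
\]
Lemma \ref{lem:extend} gives $\chi=0$. As $g$ was arbitrary, $\psi$ is invariant under $\wh G$. This contradicts Theorem \ref{thm:meta}(i).\qed

\section{Consequences and applications}\label{sec:app}
In this section, $\Gamma=\Gamma_K$ is an arbitrary congruence subgroup. We use some standard properties of $K$. It contains an open normal subgroup $\prod_uK_u$, in which almost all $K_u$ are perfect, and each $K_u$ is analytic with perfect Lie algebra. Hence $K$ has finite topological abelianization. Moreover, $\prod_{u\nmid\ell}K_u$ has finite image under any continuous homomorphism to a pro-$\ell$ group.

\subsection{Homology and subgroups of small index}

\begin{corollary}
Suppose that $P(G)$ has at least two elements. Then $\Gamma$ and $K$ have the same prosolvable completion. In particular,
\[
H_1(\Gamma,\BZ)\simeq K/\ov{[K,K]},
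\]
and the pro-$\ell$ completion of $\Gamma$ is $\ell$-adic analytic for every prime $\ell$.
\end{corollary}

\begin{proof}
The first assertion follows from Corollary \ref{cor:perfect}, since $K=\wh\Gamma/C$. The others follow from the properties of $K$ above, because $H_1(\Gamma,\BZ)$ is finitely generated.
\end{proof}

\begin{corollary}
If $p\in P(G)$, then every subgroup of index less than $p$ in $\Gamma$ is a congruence subgroup.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:main} to the action of $\Gamma$ on the cosets.
\end{proof}

\subsection{Superrigidity in bounded dimension}
The next statement uses the argument of Bass, Milnor and Serre \cite[\S16]{BMS}. Note that $p$ can be arbitrarily large for fixed $n$. For rigidity results on complex representations of dimension less than $n$, for certain lattices attached to division algebras, see Klingler \cite{Kl13}.

\begin{corollary}
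Let $p\in P(G)$ and $m<p-1$. Every homomorphism $\rho:\Gamma\to\GL_m(\BQ)$ agrees on a congruence subgroup with an algebraic representation of $\Res_{k/\BQ}G$.
\end{corollary}

\begin{proof}
Since $\Gamma$ is finitely generated, $\rho(\Gamma)\subset\GL_m(\BZ_\ell)$ for almost all $\ell$. Choose such an $\ell$ which is a primitive root modulo $p$. Then $p\nmid\ell^i-1$ for $1\leq i\leq m$, so all finite quotients of $\GL_m(\BZ_\ell)$ have order prime to $p$. By Theorem \ref{thm:main}, $\rho$ extends continuously to $K$.

On an open subgroup of $K$, this extension factors through the $\ell$-adic analytic group $\prod_{u\mid\ell}K_u$. As $G$ is simply connected, its differential integrates to an algebraic representation over $\BQ_\ell$, which agrees with $\rho$ on a congruence subgroup. That subgroup is Zariski dense, so the representation is defined over $\BQ$.
\end{proof}

\subsection{Central extensions}
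Let $\wt\Gamma$ be the inverse image of $\Gamma$ in the universal cover of $\SU(n-1,1)$. It is a central extension of $\Gamma$ by $\BZ$. For cocompact lattices with $A=M_n(F)$, Stover and Toledo \cite{ST22} proved that $\wt\Gamma$ is residually finite, by means of nilpotent quotients of subgroups of finite index. Hill \cite{Hi26} proved residual finiteness for nonuniform arithmetic lattices in $\SU(2,1)$. In our situation, Deligne's argument from higher rank \cite{De78} applies instead.

\begin{corollary}
Suppose that $P(G)$ has at least two elements. Then every homomorphism from $\wt\Gamma$ to a finite solvable group is trivial on $2\BZ$.
\end{corollary}

\begin{proof}
We may assume that the homomorphism is surjective. Let $m$ be the order of the image of $\BZ$, and let $\mathcal G$ be the inverse image of $G(k)$ in the connected $m$-fold cover of $\SU(n-1,1)$. Dividing by the image of $\BZ$ gives a solvable quotient of $\Gamma$. Its kernel $\Gamma'$ is a congruence subgroup, by Corollary \ref{cor:perfect}. The inverse image of $\Gamma'$ in $\mathcal G$ retracts onto $\BZ/m$, so $\mathcal G$ splits over $\Gamma'$.

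Two splittings over a congruence subgroup differ by a homomorphism to $\BZ/m$. By Corollary \ref{cor:perfect}, they agree on a smaller congruence subgroup. Hence the images of the congruence subgroups of $\Gamma'$ under one splitting form a basis of neighborhoods of $1$ for a group topology on $\mathcal G$. The completion is a central extension of $G(\BA)$ by $\BZ/m$, whose restriction to $G(k)$ is $\mathcal G$.

Subtract this extension from the $m$-fold cover at the noncompact real place. We obtain a central extension of $G(k\otimes\BR)\times G(\BA)$ which splits over $G(k)$. With coefficients in $\BR/\BZ$, its restriction to $\SU(n-1,1)$ has order $m$. Theorem \ref{thm:meta}(iii) gives $m\leq2$.
\end{proof}

\section{Proof of a result in Section \ref{sec:local}}\label{sec:homotopy}
It remains to prove Proposition \ref{prop:homotopy}. All perfectoid spaces below lie over $\BC_p^\flat$, and $Q$ is a finite group of order prime to $p$.

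\subsection{Torsors on a family of discs}
Let $\mathbb D=\Spa\BC_p^\flat\langle z^{1/p^\infty}\rangle$ be the closed perfectoid disc. The next lemma is the only place where the hypothesis on $|Q|$ is needed.

\begin{lemma}\label{lem:disc}
For a perfectoid space $T$, pullback is an equivalence from $Q$-torsors on $T$ to $Q$-torsors on $\mathbb D\times T$.
\end{lemma}

\begin{proof}
The projection has a section, and its geometric fibers are connected. Hence every $T$-morphism from $\mathbb D\times T$ to a finite \'etale space over $T$ factors uniquely through $T$. This gives full faithfulness, and shows that essential surjectivity is \'etale local on $T$.

By \cite[Proposition 11.23]{Sc17}, we may pass to a strict localization $T=\Spa(\Omega,\Omega^+)$, with $\Omega$ algebraically closed. A torsor is then given by a finite \'etale algebra over $\Omega\langle z^{1/p^\infty}\rangle$, and this algebra comes from $\Omega\langle z\rangle$. A finite \'etale Galois cover of a closed disc over $\Omega$ whose degree is prime to $p$ is trivial \cite[\S6.3]{Be93}.
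\end{proof}

Thus, given a $Q$-torsor on $\mathbb D\times T$ and two points of $\mathbb D(\BC_p^\flat)$, the two restrictions of the torsor to $T$ are isomorphic, canonically and functorially in $T$.

\subsection{Proof of Proposition \ref{prop:homotopy}}
Choose an integer $m>1+\operatorname{rank}\CN$. A positive slope of $\CN$ is at least $1/\operatorname{rank}\CN$. Hence the bundle
\[
\CN'=\mathcal Hom\bigl(\CO(\tfrac1{m-1}),\CN\bigr)
\]
also has positive slopes.

Fix a nonzero section $\eta$ of $\CO(\frac1m)$ on the Fargues--Fontaine curve of $\BC_p^\flat$. It vanishes nowhere, since $\Hom(\CO(1),\CO(\frac1m))=0$. Its cokernel has rank $m-1$, degree $1$ and positive slopes. So we have an exact sequence
\begin{equation}\label{eq:eta}
0\longrightarrow\CO\overset{\eta}{\longrightarrow}\CO(\tfrac1m)\longrightarrow\CO(\tfrac1{m-1})\longrightarrow0 .
\end{equation}
The space $\Ban(\CO(\frac1m))$ is an open perfectoid disc \cite[Proposition II.2.5]{FS}. We identify $\mathbb D$ with a closed subdisc containing $0$ and $\eta$.

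Let $T$ be a perfectoid space over $Z$. By a \emph{path} over $T$ we mean a homomorphism $\beta:\CO(\frac1m)\to\CN_T$ with $\beta(\eta)=\nu$. By \eqref{eq:eta}, the obstruction to the existence of a path lies in $H^1(\CN'_T)$. This group vanishes \'etale locally on $T$, because the slopes of $\CN'$ are positive \cite[Proposition II.3.4]{FS}. So paths exist locally.

A path defines a morphism $\mathbb D\times T\to\Ban(\CN)$ whose restrictions at $0$ and $\eta$ are the sections $0$ and $\nu$. Pulling back $\CT$ and applying Lemma \ref{lem:disc}, we obtain an isomorphism
\[
\theta_\beta:0^*\CT|_T\overset{\sim}{\longrightarrow}\nu^*\CT|_T,
\]
functorially in $(T,\beta)$. If $\theta_\beta$ does not depend on $\beta$, then these isomorphisms descend to $Z$ and we are done.

Two sections of a finite \'etale space are equal if they agree at all geometric points of rank one. So we may take $T$ to be such a point. The paths then form a torsor under $\Ban(\CN'_T)$, and $\beta\mapsto\theta_\beta$ is a morphism from this torsor to a finite set. Apply the construction of paths to $\CN'_T$, with a larger value of $m$. It shows that any two $T$-points of the torsor lie in the image of a closed disc. The disc is connected, so $\theta_\beta$ takes the same value at both points.\qed

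\end{document}
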